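\documentclass[letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\begin{document}

\title{The Update--Query Trade-off of Dynamic Range Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the trade-off between update time and query time for dynamic
two-dimensional orthogonal range counting in the cell probe model. With cells
of $\Theta(\lg n)$ bits and amortized update time $t_u\ge\lg n$, the optimal
query time is
\[
t_q=\Theta\left(\frac{\lg n}{\lg t_u}\cdot\frac{\lg n}{\lg(2+t_u/\lg n)}\right),
\]
and for $t_u\le\lg n$ it is $2^{\Theta(\lg n/t_u)}\cdot\lg^2n/\lg\lg n$. In
particular, logarithmic update time forces $t_q=\Omega(\lg^2n/\lg\lg n)$. The
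best previous bound at this update time was $\Omega((\lg n/\lg\lg n)^2)$, proved
by Larsen [STOC'12] for weighted points and recently by Ko for range parity
with zero error.

Our lower bound needs no weights. It holds when a query returns only the parity
of the count, and when that parity may be wrong with probability $1/3$.
\end{abstract}

\section{Introduction}
Orthogonal range counting has long been a test case for data structure lower
bounds. In its dynamic two-dimensional form, up to $n$ points of
$[n]\times[n]$ are inserted one at a time, where $[n]=\{0,\dots,n-1\}$. A query
$(x,y)$ asks for the number of inserted points that it \emph{dominates}, that
is, the number of $(x',y')$ with $x'\le x$ and $y'\le y$. In the \emph{weighted}
problem it asks for their total weight, and in \emph{range parity} for their
number modulo $2$.

Larsen~\cite{Lar12} proved that the weighted problem needs query time
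$\Omega((\lg n/\lg\lg n)^2)$ when the update time is polylogarithmic, and
Ko~\cite{Ko26b} has just obtained the same bound for range parity. These bounds
treat all polylogarithmic update times alike. Data structures do not: the
standard way of reaching update time $O(\lg n)$ slows the queries down by a
factor $\lg\lg n$. In this paper we show that this slowdown is necessary, and we
determine the rest of the trade-off curve as well.

\subsection{The Cell Probe Model}
In the cell probe model~\cite{Yao81}, memory consists of cells of $w\ge\lg n$
bits with addresses in $[2^w]$, all initially zero. An operation adaptively reads
and writes cells, and is charged only for these probes. All operations may
consult one common random tape.

A data structure has \emph{amortized update time} $t_u$ if every sequence of $n$
insertions makes at most $nt_u$ probes in expectation. It has \emph{expected
average query time} $t_q$ if, after every sequence of at most $n$ insertions, a
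uniformly random query makes at most $t_q$ probes in expectation. Its
\emph{error probability} is the largest probability of a wrong answer, over all
such sequences and all queries.

\paragraph{Previous Results.}
Fredman and Saks~\cite{FS89} proved $t_q=\Omega(\lg n/\lg(wt_u))$ for partial
sums, the one-dimensional version of our problem. \Pat{} and
Demaine~\cite{PD06} then found the exact trade-off for partial sums of
word-size integers. Their curve changes its behaviour at $t_u=\Theta(\lg n)$,
and ours will too.

In two dimensions, \Pat~\cite{Pat07} proved
$\max\{t_u,t_q\}=\Omega((\lg n/\lg\lg n)^2)$ for weights of $\lg^{2+\eps}n$ bits.
The main theorem of Larsen~\cite{Lar12} is
\begin{equation}\label{eq:larsen}
t_q=\Omega\big((\lg n/\lg(wt_u))^2\big)
\end{equation}
for $\Theta(\lg n)$-bit weights and worst case update time. Weinstein and
Yu~\cite{WY16} gave a version that allows amortization and errors.

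Without weights, Larsen, Weinstein and Yu~\cite{LWY20} proved
$\widetilde\Omega(\lg^{3/2}n)$ for range parity. Ko reached
$\Omega((\lg n/\lg\lg n)^2)$, first for a Boolean multiphase
problem~\cite{Ko26a} and then for range parity~\cite{Ko26b}. The latter result
assumes zero error and leaves bounded error open. It matches the data structure
of He and Munro~\cite{HM14}, whose update and query times are both
$O((\lg n/\lg\lg n)^2)$. It thus settles the value of $\max\{t_u,t_q\}$ for zero
error, but not the cost of faster updates.

\paragraph{Our Results.}
We prove that range parity, with amortized updates and bounded error, requires
\[
t_q=\Omega\left(\frac{\lg n}{\lg(wt_u)}\cdot
\frac{\lg n}{\lg(2+wt_u/\lg^2n)}\right),
\]
and that the bound grows exponentially in $\lg^2n/(wt_u)$ once $wt_u$ drops below
$\lg^2n$ (Theorem~\ref{thm:main}). Range parity reduces to counting, weighted or
not, so this implies the query bounds of Larsen and of Ko, and extends the
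latter to bounded error. For $w=\Theta(\lg n)$ it is asymptotically larger than
\eqref{eq:larsen} whenever $t_u\le\lg^{1+o(1)}n$.

For $w=\Theta(\lg n)$, classical data structures for unweighted counting match
the new bound at every update time from $1$ to $n^{\Omega(1)}$
(Theorem~\ref{thm:upper}). The match is up to a constant factor for
$t_u\ge\lg n$, and up to the constant in the exponent for smaller $t_u$. We do
not claim that the bound is tight for weighted points.

\paragraph{Overview.}
Section~\ref{sec:tech} reviews the techniques we build on and outlines ours.
Section~\ref{sec:dyn} proves the lower bound, using two lemmas about static
point sets that are proved in Section~\ref{sec:static}.
Section~\ref{sec:upper} gives the upper bounds, and Section~\ref{sec:conclude}
discusses what remains open.

\section{Techniques}\label{sec:tech}
This section is informal. We take $w=\Theta(\lg n)$ and $t_u=\Theta(\lg n)$.

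\paragraph{Fredman and Saks~\cite{FS89}, Larsen~\cite{Lar12}.}
The chronogram cuts the updates into epochs whose lengths shrink by a factor
$\beta$ towards the query, and assigns each cell to the epoch that last wrote
it. Larsen showed by cell sampling~\cite{PTW10} that a query reads
$\Omega(\lg n/\lg\lg n)$ cells of each epoch. Otherwise a small sample of these
cells would answer enough queries to compress the epoch. The decoder in this
argument is sent every cell written after the epoch. This forces $\beta$ to be
polylogarithmic, so there are only $\lg n/\lg\lg n$ epochs.

\paragraph{\Pat{} and Demaine~\cite{PD06}, \Pat{} and Tarni\c{t}\u{a}~\cite{PT07}.}
It is cheaper to send only the cells of the epoch that later updates
\emph{read}, and to let the decoder redo those updates. On average over the
epochs, this allows $\beta$ to be a large constant. The message is then a small
constant fraction of the entropy of the epoch.

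\paragraph{Ko~\cite{Ko26b}.}
When a query reads a cell outside the sample, the decoder cannot tell whether
the epoch wrote it. Larsen names the queries for which this does no harm, which
one-bit answers cannot pay for. Following~\cite{LWY20}, Ko instead estimates
the parity of a large batch of queries. Cells that are unlikely to have been
written are handled by signed corrections, which cancel in expectation. The
likely ones are collected in a \emph{cover} and a short list, and the cover is
rarely visited by an averaging argument over probe frequencies. Our likely
cells, cover, list and signed corrections are adapted from his paper.

\paragraph{Our Technique.}
We want $\Omega(\lg n)$ epochs with $\Omega(\lg n/\lg\lg n)$ probes in each. The
simulation may lose a factor $n^{\delta}$ per query, for a small constant
$\delta$. Three things stand in the way.

First, the decoder now receives $\delta k\lg n$ bits of advice about an epoch of
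$k$ points. Points with random one-bit weights have too little entropy to
survive this, so we hide their \emph{positions}. We reveal the ordinates digit
by digit, and call a digit free if the advice leaves it uniform. A potential
function shows that the parity of a batch is very hard to predict if its
queries pass close to many free digits (Lemma~\ref{lem:hard}).

Second, probe frequencies separate epochs only up to polylogarithmic factors. A
query therefore visits the cover $\lg\lg n$ times more often than it reads a
cell of the epoch, and we can lose only a constant factor per visit. We send a
random constant fraction $Z$ of the unwritten cover cells and keep the queries
whose visits all fall in $Z$. Random sets of this kind appear in the
disjointness protocol of H{\aa}stad and Wigderson~\cite{HW07}. Related devices
are the separators of~\cite{PD06} and the Bloom filter of~\cite{Pat07}.

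Third, $Z$ is itself long advice, and it might reveal exactly the digits that
matter to the few queries it keeps. We show that the kept queries are spread
over the plane almost as evenly as random ones (Lemma~\ref{lem:spread}). The
reason is that a small set of queries cannot be dense in boxes of many different
shapes around a typical one of its members.

\section{Range Parity}\label{sec:dyn}
Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ for which the following holds. Consider a data
structure for range parity with cell size $w\ge\lg n$, amortized update time
$t_u\ge1$, expected average query time $t_q$ and error probability at most
$1/3$, where $wt_u\le n^c$. Then
\begin{equation}\label{eq:main1}
t_q=\Omega\left(\frac{\lg n}{\lg(wt_u)}\cdot
\frac{\lg n}{\lg(2+wt_u/\lg^2n)}\right).
\end{equation}
If moreover $wt_u\le\lg^2n$, then
\begin{equation}\label{eq:main2}
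t_q=\Omega\left(2^{c\lg^2n/(wt_u)}\cdot\frac{\lg^2n}{\lg\lg n}\right).
\end{equation}
\end{theorem}

The proof uses three constants. We set $\gamma=2^{-17}$, take $\eps$ small
enough in terms of $\gamma$, and take $\delta$ small enough in terms of $\eps$.
Throughout, $n$ is sufficiently large.

We first normalize the data structure. Round $n$ down to a power of $3$, take
the majority of a constant number of independent copies, and cut off slow
queries. This changes $w$ and $t_u$ by constant factors. Afterwards every query
reads at most $T=O(t_q)$ cells, and a uniform query errs with probability at
most $\eps$. The query is the last operation we consider, so we may assume that
it writes nothing and reads no cell twice.

\paragraph{Hard Distribution.}
For $i\in[n]$, the $i$'th insertion has a uniform and independent ordinate in
$[n]$. Its abscissa is obtained by reversing the $\lg_3n$ ternary digits of $i$.
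If $k$ is a power of $3$, any $k$ consecutive insertions therefore place exactly
one point in each of the slabs $[jn/k,(j+1)n/k)\times[n]$.

We stop after $\tau$ insertions, for a uniform integer $\tau\in(n/2,n]$, and ask a
uniform query. The \emph{age} of one of these $\tau$ insertions is the number of
insertions between it and the query.

\paragraph{A Chronogram.}
Let $\beta\ge3$ be a power of $3$. The \emph{scales} are the powers $k$ of $\beta$
in $[n^{1/2},n^{3/4}]$, and $\Sigma$ is their number. There are $J$ epochs at each
scale, each consisting of $k$ consecutive insertions. We use two layouts.
\begin{itemize}
\item $J=1$. The epoch has the ages in $[2k/\beta,\,2k/\beta+k)$. Put
  $\zeta=1/\beta$.
\item $J=\beta-1$. The epochs have the ages in $[jk,(j+1)k)$ for
  $1\le j<\beta$. Put $\zeta=1$.
\end{itemize}
In both layouts the $J\Sigma$ epochs are disjoint. Let $W=(\beta wt_u)^4$.

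\begin{lemma}\label{lem:probes}
Suppose that $W\le n^\delta$ and $\zeta wt_u\lg\beta\le\delta\lg^2n$. Then
$T>\eps\delta\cdot J\Sigma\lg_Wn$.
\end{lemma}

Note that $\Sigma=\Theta(\lg_\beta n)$ when $W\le n^\delta$. To deduce
Theorem~\ref{thm:main}, put $\varrho=wt_u/\lg^2n$.

For~\eqref{eq:main1}, take $J=1$ and let $\beta$ be the least power of $3$ above
$(2(2+\varrho)/\delta)^2$. Since $\lg\beta\le2\sqrt\beta$, the lemma applies if $c$
is small enough. We have $\lg\beta=O(\lg(2+\varrho))$ and $\lg W=O(\lg(wt_u))$,
which gives the bound.

For~\eqref{eq:main2} we may assume $\varrho\le\delta/16$, as it otherwise follows
from~\eqref{eq:main1}. Take $J=\beta-1$, where $\beta$ is the largest power of $3$
with $\lg\beta\le\delta/(8\varrho)$. Since $1/\varrho\le\lg n$, we have
$W\le n^\delta$, and the lemma gives
\[
T=\Omega\left(\frac{\beta}{\lg\beta}\cdot\frac{\lg^2n}{\lg\beta+\lg\lg n}\right)
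=\Omega\left(\sqrt\beta\cdot\frac{\lg^2n}{\lg\lg n}\right).
\]

It remains to prove Lemma~\ref{lem:probes}. From here on, the constants hidden
by $O(\cdot)$ do not depend on $\eps$ or $\delta$.

\subsection{Bounding the Probes to an Epoch}
Choose one of the $J\Sigma$ epochs uniformly at random, and let $k$ be its length.
Put
\[
A=\delta\lg_Wn,\qquad s=\delta\lg_\beta n,\qquad p=W^{-30},\qquad
K=\lceil pk/W\rceil .
\]
Assume for contradiction that $T\le\eps AJ\Sigma$. We will use that
\[
A\ge1,\qquad s=A\lg_\beta W,\qquad W^A=\beta^s=n^\delta,\qquad
T\le W,\qquad K\ge n^{1/3}.
\]

Let $\U$ be the ordinates of the $k$ points of the epoch. Let $\Pi$ consist of the
random tape, $\tau$, the choice of epoch and all other ordinates. Given $\Pi$, the
variable $\U$ is uniform. An encoder knows $\Pi$ and $\U$, and a decoder knows
$\Pi$. For a query $q$, let $\chi(q)=1$ if $q$ dominates an even number of points
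\emph{of the epoch}, and $\chi(q)=-1$ otherwise. Given $\Pi$, the correct answer to
$q$ and $\chi(q)$ determine each other.

The \emph{true} contents of a cell are its contents at the time of the query. Let
$D$ be the set of cells whose last write before the query is in the epoch. Let
$f(a)$ be the fraction of queries that read cell $a$, so that $\sum_af(a)\le T$.
Finally, consider the cells that some insertion between the epoch and the query
reads at a moment when their last write is in the epoch. Let $R$ list their
addresses and the contents read.

\begin{lemma}\label{lem:avg}
We have $\E[|D|/k]\le2t_u$ and $\E[|R|/k]\le10\zeta t_u/\Sigma$. Furthermore,
\[
\E\sum_{a\in D}f(a)\le\eps A,\qquad
\E\,\frac{|\{a:f(a)\ge1/k\}|}{k}\le2\eps AJ,\qquad
\E\sum_{a:\,W^{-32}<kf(a)<1}f(a)\le33\eps sJ .
\]
\end{lemma}
\begin{proof}
An insertion lies in a given epoch for at most $k$ of the at least $n/2$ values
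of $\tau$. This gives the first bound.

Consider a read made $z$ insertions after the last write to the same cell. It can
contribute to $R$ for the epoch with ages $[g,g+k)$ only if $z<g+k$, and then for
at most $\min\{g,z,k\}$ values of $\tau$. Fix one epoch at each scale and sum
$\min\{g,z,k\}/k$ over those with $z<g+k$. If $J=1$, only scales $k>z/2$ occur.
The smallest contributes at most $2/\beta$, and the others at most $3/\beta$
together. If $J=\beta-1$, only scales $k>z/\beta$ occur. The smallest contributes
at most $1$, and the others at most $3/2$ together. So the sum is at most $5\zeta$.
Multiplying by the expected number of reads, at most $nt_u$, and dividing by
$\Sigma n/2$ gives the second bound.

For the rest, fix everything except the choice of epoch. This fixes $f$. The sets
$D$ of different epochs are disjoint. A cell $a$ has
$\sum_{k\ge1/f(a)}1/k\le2f(a)$, the sum being over scales. It satisfies
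$W^{-32}<kf(a)<1$ for at most $33\lg_\beta W$ scales. Now use
$\sum_af(a)\le T\le\eps AJ\Sigma$.
\end{proof}

Given $R$, the decoder can run the insertions before the epoch, skip the epoch,
and run the later insertions. He answers a read from $R$ if the cell is listed
there and he has not overwritten it since the epoch, and from his own memory
otherwise. Every read is answered correctly. We call the resulting contents the
\emph{old} contents. They agree with the true contents outside $D$.

\paragraph{Likely Cells.}
Call the input \emph{ordinary} if $|D|\le kW$. By Lemma~\ref{lem:avg}, this fails
with probability $o(1)$. A \emph{sample} $C=(C_1,C_2)$ consists of two independent
subsets of $D$, each containing every cell independently with probability $p$.
The cells of $C_1$ come with their true contents. For an address $a$, define
\[
\alpha_a=\Pr[\,a\in D\mid\Pi,R,C_1,C_2\cap[a]\,],\qquad
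\Lambda(C)=\{a:\alpha_a>W^{-2}\}.
\]
The cells in $\Lambda(C)$ are \emph{likely}. The decoder can compute them from
$\Pi$, $R$ and $C$. If we fix $\Pi,R,C_1$ and expose $C_2$ in order of address, then
$a$ enters $C_2$ with conditional probability $p\alpha_a$.

Call $C$ \emph{small} if $|C_1|,|C_2|\le2pkW$ and $|\Lambda(C)|\le6kW^3$. Then
\begin{equation}\label{eq:small}
\Pr[\text{the input is ordinary and $C$ is not small}\mid\Pi]\le3e^{-pkW/3}.
\end{equation}
For $|C_1|$ and $|C_2|$ this is the Chernoff bound. For $\Lambda(C)$, the exposure
above gives $\E\exp(\frac p2\sum_a\alpha_a-|C_2|)\le1$. The exponent is at least
$pkW$ when $|C_2|\le2pkW$ and $|\Lambda(C)|>6kW^3$.

\paragraph{The Advice.}
Before any sample is drawn, the encoder gives the decoder the \emph{advice}
$E=(R,L,L_1,H,Z)$. Its last four parts are sets of addresses, built as follows.
\begin{enumerate}
\item Start with $L=\emptyset$. If the input is ordinary, repeat the following as
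  long as possible. Find a small sample $C$, possible for the actual input, such
  that more than $pkW^3$ cells of $\Lambda(C)\cap D$ are outside $L$, and add
  $\Lambda(C)$ to $L$. There are at most $kW/(pkW^3)=W^{28}$ rounds, so
  $|L|\le6kW^{31}$. We call $L$ the \emph{cover}.
\item Let $L_1$ contain $L\cap D$, and each cell of $L\setminus D$ independently
  with probability $1/J$.
\item Let $H=\{a\in L_1\setminus D:f(a)\ge1/k\}$, and put $L_2=L_1\setminus H$.
\item Let $Z$ contain each cell of $L_2\setminus D$ independently with probability
  $1/\beta$.
\end{enumerate}
Observe that $L\cap D\subseteq L_2\setminus Z$. Let $I$ be the mutual information
between $\U$ and $E$, conditioned on the value taken by $\Pi$.

\begin{lemma}\label{lem:advice}
$\E[I/k]=O(\delta\lg n)$.
\end{lemma}
\begin{proof}
We use the chain rule over the five parts. The list $R$ takes $O(w|R|+1)$ bits,
and by Lemma~\ref{lem:avg},
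\[
\E[w|R|/k]=O(\zeta wt_u\lg\beta/\lg n)=O(\delta\lg n).
\]
The cover is determined by the samples chosen in step 1, which take
$O(W^{28}\cdot pkWw)=O(k)$ bits.

The information added by $L_1$ is at most the expected relative entropy of its
law, given the input, with respect to any law that depends only on the earlier
parts. Comparing with the set that contains each cell of $L$ with probability
$1/J$ bounds it by the expectation of $|D|\lg J$. In the same way, $Z$ adds at most
the expectation of $|D|\lg\frac1{1-1/\beta}$. In both layouts, these two terms sum
to $O(\zeta|D|\lg\beta)$. Since $w\ge\lg n$, they contribute
$O(\zeta t_u\lg\beta)=O(\delta\lg n)$ to $\E[I/k]$.

Finally, $H$ is a subset of $L$ and so takes
$O(\lg n)+|H|\lg(6ekW^{31}/|H|)=O(|H|\lg W+k)$ bits. Step 2 and
Lemma~\ref{lem:avg} give $\E[|H|/k]\le2\eps A$, and $A\lg W=\delta\lg n$.
\end{proof}

\paragraph{Boxes and Zones.}
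Let $d=\lg_3k$ and $h=\lceil14\lg_3W\rceil$, so that $h\le d/2$. The \emph{levels}
are the integers $l$ with $d/2<l\le d$. Their number $m$ is at least
$\frac17\lg n$. We write ordinates in ternary, most significant digit first.

A \emph{box} of level $l$ is a set $X\times Y$, where $X$ is one of the intervals
$[j3^ln/k,(j+1)3^ln/k)$ and $Y$ consists of the ordinates with a given prefix of
$l-1$ digits. Every box contains a $3/k$ fraction of the queries. A \emph{big box}
of level $l$ is defined in the same way with a prefix of $l-1-h$ digits, so it is
a union of $3^h$ boxes. Let $B_l(q)$ be the box of level $l$ that contains $q$.

For a point $P$ of the epoch and $1\le l\le d$, let $(P,l)$ denote the $l$'th digit
of its ordinate. We order these $kd$ digits by $l$, and for equal $l$ from left to
right. Suppose that a digit has distribution $(\pi_0,\pi_1,\pi_2)$ given $\Pi$, $E$
and the earlier digits, and that its value is $j$. We flag it as \emph{free} with
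probability $\min_i\pi_i/\pi_j$, using a fresh coin. The earlier flags say nothing
about a digit beyond what the earlier digits do. Hence:
\begin{quote}
A digit is uniform given $\Pi$, $E$, the earlier digits and their flags, and the
fact that it is free.
\end{quote}
A digit fails to be free with conditional probability $1-3\min_i\pi_i$. This is at
most three times the statistical distance of $\pi$ from uniform. The relative
entropies of the distributions $\pi$ with respect to uniform have expected sum at
most $I$. So Pinsker's inequality, concavity and Lemma~\ref{lem:advice} give
\begin{equation}\label{eq:free}
\E\big[\text{fraction of digits that are not free}\big]
\le3\sqrt{\E[I/(kd)]}=O(\sqrt\delta).
\end{equation}

Now let $l$ be a level, and let $\sigma$ be the first $l-1$ digits of the ordinate
of $P$. Among the points of the epoch, let $P^+$ be the nearest to the right of $P$
whose ordinate begins with $\sigma$. Let $P^-$ be the nearest to the left of $P$
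whose ordinate begins with $\sigma1$. The digit $(P,l)$ is \emph{regular} if
$P^-$, $P$ and $P^+$ exist and lie, respectively, in the left third, the central
ninth and the right third of one box of level $l$. Its \emph{zone} is then the set
of queries whose abscissa is in $[x(P^-),x(P^+))$ and whose ordinate begins with
$\sigma1$. A regular digit that is free is \emph{active}.

Regularity and the zone are determined by the earlier digits. The zone lies inside
the box. A box has at most one regular digit, since $P$ must be the last point of
the box before its right third. Moreover, for each level $l$,
\begin{equation}\label{eq:regular}
\Pr[\text{a uniform query lies in the zone of a regular digit of level }l]
\ge16\gamma .
\end{equation}
Indeed, with probability $1/9$ the query is in the middle third of its box and its
ordinate has $l$'th digit $1$. Each of the $3^l$ points in the vertical strip of
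the box lies in the box independently with probability $u=3^{1-l}$. Consider the
event that the box holds exactly three points, one in each prescribed part, and
that the leftmost has $l$'th digit $1$. It has probability at least
$\frac19(1-u)^{3/u}\ge\frac1{9\cdot64}$, and $1/(81\cdot64)>16\gamma$.

Let $g(q)$ be the number of active digits whose zone contains $q$. The query $q$ is
\emph{good} if $g(q)\ge4\gamma m$. A \emph{batch} is a sequence
$Q=(q_1,\dots,q_K)$ of queries. We put $\chi(Q)=\prod_i\chi(q_i)$, and call $Q$
good if all its queries are. A pair $(i,l)$ is a \emph{repeat} if $q_i$ shares its
big box of level $l$ with some $q_{i'}$, $i'<i$. The batch is \emph{well spread} if
it has at most $\gamma Km$ repeats. We write $\E_q$ and $\E_Q$ for averages over
uniform queries and uniform batches.

The next lemma says that the parity of a good, well spread batch is hard to
predict.

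\begin{lemma}\label{lem:hard}
Condition on any values of $\Pi$ and $E$. Let $\phi$ be a fixed function from
batches to $[-1,1]$ that vanishes on batches that are not well spread. With
probability at least $1-2^{-W^6K}$ over $\U$ and the flags,
\[
\big|\E_Q\big[\phi(Q)\chi(Q)\one[Q\text{ is good}]\big]\big|
\le2^{-\gamma Km/200}.
\]
\end{lemma}

The following lemma will show that the queries kept by $Z$ do not crowd into a few
boxes.

\begin{lemma}\label{lem:spread}
Let every query $q$ have a set $N(q)$ of at most $s$ addresses, such that each
address is in $N(q)$ for at most a $1/k$ fraction of the queries. Let $Z$ contain
each of these addresses independently with probability $1/\beta$, and put
$\psi(q)=\beta^{|N(q)|}\one[N(q)\subseteq Z]$. Call a box \emph{overloaded} if the
average of $\psi$ over it exceeds $1/\eps$. Then
\[
\E_Z\E_q\big[\psi(q)\cdot|\{l:B_l(q)\text{ is overloaded}\}|\big]
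\le2\eps m+O(s\lg\beta).
\]
\end{lemma}

We prove both lemmas in Section~\ref{sec:static}, and first show how they lead to a
contradiction.

\paragraph{Weighting the Queries.}
Let $N(q)$ be the set of cells of $L_2\setminus D$ that $q$ reads. Call $q$
\emph{fast} if the input is ordinary, $q$ reads at most $A$ cells of $D$, and
$|N(q)|\le s$. Every cell $a\in L_2\setminus D$ has $f(a)<1/k$. The cells of $L$
with $kf(a)\le W^{-32}$ have total frequency at most $6/W$. So step 2 of the advice
and Lemma~\ref{lem:avg} give $\E|N(q)|\le33\eps s+6/W$. By Markov's inequality and
Lemma~\ref{lem:avg}, a uniform query is fast with probability $1-O(\eps)$.

Let $\psi(q)=\beta^{|N(q)|}\one[N(q)\subseteq Z]$ if $q$ is fast, and $\psi(q)=0$
otherwise. Thus $\psi\le n^\delta$, and averaging $\psi(q)$ over $Z$ gives the
indicator that $q$ is fast. Let $e(q)=1$ if the data structure answers $q$
correctly, and $e(q)=-1$ otherwise.

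\begin{lemma}\label{lem:corr}
With probability at least $\gamma n^{-\delta}$ over $\Pi$, $\U$, $E$ and the flags,
\begin{equation}\label{eq:corr}
\E_Q\Big[\one[Q\text{ is good and well spread}]\prod_{i=1}^K\psi(q_i)e(q_i)\Big]
\ge\gamma^K/2 .
\end{equation}
\end{lemma}
\begin{proof}
Define overloaded boxes with respect to this $\psi$, and put
\[
M=\E_q\psi(q),\qquad
S=\E_q\big[\psi(q)e(q)\one[q\text{ is good}]\big],\qquad
V=\frac1m\E_q\big[\psi(q)\cdot|\{l:B_l(q)\text{ is overloaded}\}|\big].
\]
Then $\E M\le1$. Apply Lemma~\ref{lem:spread} with $N(q)$ replaced by $\emptyset$
for the queries that are not fast, which can only increase $\psi$. This gives
$\E V\le2\eps+O(\delta)=O(\eps)$.

Let $g_0(q)$ be the number of regular digits whose zone contains $q$. Neither $g_0$
nor $e$ depends on $Z$. Averaging over $Z$ first and using~\eqref{eq:regular}, we
get
\[
\E[\psi(q)g_0(q)/m]\ge16\gamma-O(\eps),\qquad
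\E\big[\psi(q)\one[e(q)=-1]\big]\le\eps .
\]
A regular digit that is not free, and whose box is not overloaded, contributes at
most $3/(\eps k)$ to $\E_q[\psi(q)(g_0(q)-g(q))]$. So~\eqref{eq:free} gives
\[
\E[\psi(q)(g_0(q)-g(q))/m]\le\E V+O(\sqrt\delta/\eps)=O(\eps).
\]
Since $\one[q\text{ is good}]\ge g(q)/m-4\gamma$, it follows that
$\E S\ge12\gamma-O(\eps)$. Hence $S-\gamma M-V/\sqrt\eps$ has expectation at least
$2\gamma$. It never exceeds $n^\delta$, so it is at least $\gamma$ with probability
at least $\gamma n^{-\delta}$. Fix such an outcome. Then $M\ge S\ge\gamma$,
$S\ge\gamma M$ and $V\le\sqrt\eps M$.

Draw $q_1,\dots,q_K$ independently with density $\psi/M$. Let $X_i\in[0,1]$ be the
fraction of levels $l$ for which $(i,l)$ is a repeat. At any level the earlier
queries occupy at most $K$ big boxes. Treating overloaded boxes separately, we get
\[
\E[X_i\mid q_1,\dots,q_{i-1}]\le\frac VM+K\cdot\frac{3^{h+1}}{k}\cdot\frac1{\eps M}
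\le2\sqrt\eps ,
\]
because $K3^{h+1}/k=O(W^{-17})$. By the Chernoff bound, $\sum_iX_i>\gamma K$ has
probability at most $(6\sqrt\eps/\gamma)^{\gamma K}\le(\gamma/2)^K$. Thus the batches
that are not well spread contribute at most $(\gamma M/2)^K\le(S/2)^K$ to
$\E_Q\prod_i\psi(q_i)$. Without the restriction to well spread batches, the left
side of~\eqref{eq:corr} equals $S^K$. With it, it is at least
$S^K-(S/2)^K\ge\gamma^K/2$.
\end{proof}

We now show that a short message lets the decoder estimate the product
$\prod_i\psi(q_i)e(q_i)\chi(q_i)$.

\paragraph{Encoding.}
Suppose that the input is ordinary. For a small sample $C$, the message consists of
$C$ and the list
\[
F=(\Lambda(C)\cap D)\setminus L .
\]
The construction of the cover ensures that $|F|\le pkW^3$. The message therefore
takes $O(pkW^3w)$ bits, and we pad it to $W^5K$ bits. The encoder's choice of $C$ is
specified in the analysis.

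\paragraph{Decoding.}
The decoder knows $\Pi$, $E$ and the message. For each batch $Q$ he computes a real
number as follows.
\begin{enumerate}
\item He runs each query of $Q$. A probe to a cell of $C_1$ is a \emph{hit} and is
  answered with the true contents. Any other probe is a \emph{blank} and is answered
  with the old contents. Using $\Pi$, he turns the output of $q_i$ into a guess
  $o_i\in\{1,-1\}$ for $\chi(q_i)$.
\item Let $b_i$ be the number of blanks of $q_i$ in $L_2$. He \emph{rejects} if some
  query has more than $A$ hits, has $b_i>s$, or has a blank in $L_2\setminus Z$.
\item Let $\mathcal H$ and $\mathcal B$ be the sets of all hit addresses and all
  blank addresses of the batch. For $a\in\mathcal B\setminus L$ he puts
  \[
  \omega_a=\begin{cases}
  \one[a\notin D]&\text{if }a\in\Lambda(C),\\
  1-\one[a\in C_2]/p&\text{otherwise.}
  \end{cases}
  \]
  In the first case he reads the value off $F$. He sets $\phi^*(Q)=0$ if he has
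  rejected, and otherwise
  \[
  \phi^*(Q)=p^{-|\mathcal H|}\prod_{i=1}^K\beta^{b_i}o_i
  \prod_{a\in\mathcal B\setminus L}\omega_a .
  \]
\item Let $X=|(\mathcal B\cap C_2)\setminus\Lambda(C)|$. He outputs
  $\phi(Q)=\phi^*(Q)$ if $X\le33KA$, and $\phi(Q)=0$ otherwise.
\end{enumerate}
The formulas define $\phi^*$ and $X$ for all samples. We put $\phi=0$ when the sample
is not small. Since $\beta^s=W^A=n^\delta$,
\begin{equation}\label{eq:size}
|\phi^*|\le W^{31KA}p^{-X}\qquad\text{and}\qquad
|\phi|\le W^{1021KA}=n^{1021\delta K}.
\end{equation}

\paragraph{Analysis.}
Fix an ordinary input, the advice and a batch $Q$, and draw the sample at random. We
claim that
\begin{equation}\label{eq:unbiased}
\E_C\,\phi^*(Q)=\prod_{i=1}^K\psi(q_i)e(q_i)\chi(q_i).
\end{equation}
Fix $C_1$, which fixes the runs. Whether $a$ is likely depends only on $C_2\cap[a]$.
In either case, the conditional expectation of $\omega_a$ given $C_2\cap[a]$ is
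$\one[a\notin D]$. Averaging over $C_2$ from the largest address down therefore turns
$\prod_a\omega_a$ into the indicator that $\mathcal B\setminus L$ avoids $D$. A blank
in $L\cap D$ causes rejection. So only those $C_1$ contribute for which no blank is
in $D$.

This happens exactly when $C_1$ contains all cells of $D$ that the true runs of the
batch read. The simulated runs are then the true runs, and the probability of this
event cancels the factor $p^{-|\mathcal H|}$. On the true runs we have
$b_i=|N(q_i)|$ and $o_i=e(q_i)\chi(q_i)$, and the decoder rejects exactly when some
$\psi(q_i)$ is zero. This proves~\eqref{eq:unbiased}.

Next we bound the effect of step 4, now averaging over the input as well. Given
$\Pi$, $R$ and $C_1$, the set $\mathcal B$ is fixed and has at most $KT\le KW$
elements. When $C_2$ is exposed in order, each element increases $X$ with conditional
probability at most $pW^{-2}$. Hence $\E[(W/p)^X\mid\Pi]\le(1+1/W)^{KW}\le e^K$, and
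by~\eqref{eq:size},
\[
\E\big[|\phi^*(Q)|\,\one[X>33KA]\;\big|\;\Pi\big]\le W^{31KA-33KA}e^K\le W^{-K}.
\]
By~\eqref{eq:small}, the samples that are not small cause a further error of at most
$n^{1021\delta K}\cdot3e^{-pkW/3}\le W^{-K}$ on ordinary inputs. Here we used
$pkW\ge KW^2/2$. Markov's inequality now shows that, except with probability
$2^{-K}$, an ordinary input and its advice satisfy
\[
\E_C\E_Q|\phi^*(Q)-\phi(Q)|\le\gamma^K/4 .
\]

The event~\eqref{eq:corr} implies that the input is ordinary. Combining the last
bound with Lemma~\ref{lem:corr} and~\eqref{eq:unbiased}, we find that with
probability at least $\gamma n^{-\delta}-2^{-K}$ there is a sample for which
\begin{equation}\label{eq:final}
\E_Q\big[\phi(Q)\chi(Q)\one[Q\text{ is good and well spread}]\big]\ge\gamma^K/4 .
\end{equation}
This sample must be small, and it is the one that the encoder sends.

On the other hand, fix $\Pi$ and $E$. Each of the at most $2^{W^5K}$ possible
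messages determines a function
$n^{-1021\delta K}\phi(Q)\one[Q\text{ is well spread}]$, to which
Lemma~\ref{lem:hard} applies. By a union bound, except with probability $2^{-K}$, the
left side of~\eqref{eq:final} is at most
\[
n^{1021\delta K}\cdot2^{-\gamma Km/200}\le n^{(1021\delta-\gamma/1400)K}<\gamma^K/4
\]
for every message. Since $\gamma n^{-\delta}>2\cdot2^{-K}$, this is a contradiction,
and Lemma~\ref{lem:probes} follows.

\section{The Static Setup}\label{sec:static}
The two remaining lemmas concern only the geometry of a single epoch. The data
structure plays no role in their proofs.

\subsection{Proof of Lemma~\ref{lem:hard}}
We reveal the digits in order, each one just after its flag, and follow a potential
that measures how much of $\phi\chi$ has not yet cancelled. Put $v=W^6$ and
$\lambda=1.01$.

\paragraph{The Potential.}
At any moment, call a point \emph{undecided} for an ordinate $y$ if the revealed
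digits of its ordinate form a prefix of $y$. For every other point we know whether
its ordinate is at most $y$. The abscissas of the undecided points cut the row
$[n]\times\{y\}$ into \emph{segments}, each including its left end. On a segment, the
revealed digits determine $\chi$ up to a global sign. A \emph{block} is a product of
$K$ segments. The blocks partition the batches, and this partition only gets coarser
as digits are revealed.

Each batch also carries a \emph{label} $\ell=(g_1,\dots,g_K,r)$, initially zero. We
call $r=r(\ell)$ the \emph{credit}. For a block $B$, let $S(B,\ell)$ be the sum of
$\phi(Q)\chi(Q)$ over the batches in $B$ with label $\ell$. Define
\[
\Psi=\frac1{n^{2K}}\sum_B\sum_\ell\lambda^{r(\ell)}\frac{S(B,\ell)^2}{|B|}.
\]
The labels will depend only on revealed digits and flags, and hence so does $\Psi$.
Initially $\Psi\le1$. By the Cauchy--Schwarz inequality, merging blocks never
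increases $\Psi$.

Labels change only at active digits, just before the value of the digit is revealed.
At that moment, the zone of $(P,l)$ meets each of its rows in exactly two segments,
with abscissas $[x(P^-),x(P))$ and $[x(P),x(P^+))$. Call a block \emph{touched} if at
least one of its segments is in the zone. Let $\theta$ be the fraction of $\Psi$
contributed by the touched blocks, with $\theta=0$ if $\Psi=0$. The digit is
\emph{heavy} if $\theta>1/v$, and \emph{light} otherwise. For every batch, we add one
to $g_i$ for each $q_i$ in the zone. If the digit is light, we also add one to the
credit of every batch in a touched block.

All batches of a block have their labels shifted by the same vector. The update
therefore multiplies the contribution of the touched blocks by $\lambda$ if the digit
is light, and leaves $\Psi$ unchanged if it is heavy. At the end $g_i=g(q_i)$. A query
lies in at most one zone per level, so there are at most
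$(m+1)^K(Km+1)=2^{o(Km)}$ labels.

\paragraph{One Step.}
Consider an active digit $(P,l)$. Pair up the touched blocks by exchanging the left
and right segment of the zone in the first coordinate that lies in the zone. Paired
blocks $B,B'$ have received the same shift. Both segments have length between $1/9$
and $5/9$ of the width of the box, so $|B|,|B'|\le\frac56(|B|+|B'|)$.

If the digit is $0$ or $2$, then $P$ becomes decided for the rows of the zone, and
$B$ and $B'$ end up in one block. For the value $0$ the queries of the right segment
dominate $P$, and for the value $2$ they do not. Write $S=S(B,\ell)$ and
$S'=S(B',\ell)$. The two values give the same $|S|$ and $|S'|$, but opposite signs to
$SS'$. The average of $(S+S')^2/(|B|+|B'|)$ over the two values is therefore
\[
\frac{S^2+S'^2}{|B|+|B'|}\le\frac56\left(\frac{S^2}{|B|}+\frac{S'^2}{|B'|}\right).
\]
Sum this over all pairs and labels. For at least one value of the digit, merging the
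pairs multiplies the contribution of the touched blocks by at most $5/6$. All further
merges can only decrease $\Psi$. The digit is free, so it takes this value with
probability $1/3$.

Let $\Psi'$ be the potential after the step. For a light digit we get
\[
\E[\Psi'^{\,v}]\le\Psi^v\left(\tfrac23e^{0.01v\theta}+\tfrac13e^{-0.15v\theta}\right)
\le\Psi^v ,
\]
since the bracket is convex in $v\theta$ and at most $1$ at $v\theta=0$ and
$v\theta=1$. For a heavy digit we get
\[
\E[\Psi'^{\,v}]\le\Psi^v\left(\tfrac23+\tfrac13e^{-1/6}\right)\le\Psi^v/1.05 .
\]
For a digit that is not active, $\Psi'\le\Psi$. So if $t$ counts the heavy digits so
far, $\Psi^v1.05^t$ is a supermartingale. With probability at least $1-2^{-vK}$, the
final values satisfy
\begin{equation}\label{eq:super}
\Psi^v1.05^t\le2^{vK}.
\end{equation}
Fix such an outcome. We show that it satisfies the conclusion of the lemma.

For any set of labels that all have credit at least $r$, the Cauchy--Schwarz
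inequality shows that the batches with these labels contribute at most
\begin{equation}\label{eq:labels}
2^{o(Km)}\sqrt{\lambda^{-r}\Psi}
\end{equation}
in absolute value to $\E_Q[\phi\chi]$. The label of a batch determines whether it is
good. If $\Psi<2^{-Km}$, we are thus done by taking $r=0$. Otherwise
\eqref{eq:super} gives $\Psi\le2^K$ and $t\le30vKm$. By~\eqref{eq:labels}, the good
batches with credit at least $\gamma Km$ then contribute at most
$2^{-\gamma Km/150}$.

\paragraph{Batches with Little Credit.}
It remains to show that very few good, well spread batches have credit below
$\gamma Km$. Call a box \emph{hot} if it has a regular digit that is heavy. Call a
big box \emph{crowded} if it contains more than $3^{h/2}$ hot boxes of its level.
Since $3^{h/2}\ge W^7$, there are at most $30vKm/W^7\le\gamma Km$ crowded big boxes
over all levels. Let $Y(Q)$ be the number of pairs $(i,l)$ for which $B_l(q_i)$ is hot
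and its big box is not crowded.

A good batch has at least $4\gamma Km$ pairs $(i,l)$ such that $q_i$ is in the zone of
an active digit of level $l$. Discard the repeats, of which a well spread batch has at
most $\gamma Km$. The remaining pairs lie in distinct big boxes, so at most
$\gamma Km$ of them lie in crowded ones. Discard these, and also the pairs counted by
$Y(Q)$. The pairs that are left belong to distinct light digits, each of which added
one to the credit. The credit is thus at least $2\gamma Km-Y(Q)$, and it suffices to
bound the probability that a uniform batch has $Y(Q)>\gamma Km$.

Let $Y_j$ be the part of $Y$ that comes from the levels $l\equiv j\pmod h$. Fix the
abscissas of the queries and expose their ordinates digit by digit. The first $l-1-h$
digits determine the box of level $l-h$ and the big box of level $l$. The next $h$
digits select one of the $3^h$ boxes of that big box uniformly. Each pair therefore
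contributes to $Y_j$ with conditional probability at most $3^{-h/2}$, which gives
$\E\,3^{hY_j/2}\le2^{K\lceil m/h\rceil}$. If $Y>\gamma Km$, then some $Y_j$ exceeds
$\gamma Km/h$. Since $h\to\infty$ and $h\le m$,
\[
\Pr[Y>\gamma Km]\le h\cdot2^{K\lceil m/h\rceil}\cdot3^{-\gamma Km/2}
\le3^{-\gamma Km/3}.
\]
As $|\phi|\le1$, the total is at most
$2^{-\gamma Km/150}+3^{-\gamma Km/3}\le2^{-\gamma Km/200}$. This proves
Lemma~\ref{lem:hard}.

\subsection{Proof of Lemma~\ref{lem:spread}}
We combine three standard tools: an $L_2$ count of overlapping rectangles in the style
of C\'ordoba~\cite{Cor77}, the covering argument behind the Hardy--Littlewood maximal
inequality, and a planted second moment calculation as in~\cite{MNSZ22}.

We measure sets of queries as fractions of $[n]\times[n]$. Every box has measure
$b=3/k$, and two boxes whose levels differ by $\Delta$ intersect in measure at most
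$3^{-\Delta}b$. For an address $a$, let $Q_a=\{q:a\in N(q)\}$, and let $u\le b$ be its
measure. Let $\pi(a,B)$ be the density of $Q_a$ in the box $B$.

\paragraph{One Address.}
For $j\ge1$, let $\mathcal D_j$ be the set of boxes $B$, of any level, with
$\pi(a,B)\ge3^{-j}$. Each level contributes at most $3^j$ boxes to $\mathcal D_j$. So
the intersections of one box with all boxes of $\mathcal D_j$ have total measure at
most $2\cdot3^jb$. Integrate $\sum_{B\in\mathcal D_j}\one_B$ over $Q_a$ and apply the
Cauchy--Schwarz inequality. This gives
\[
|\mathcal D_j|\,3^{-j}b\le\sqrt{u}\cdot\sqrt{|\mathcal D_j|\cdot2\cdot3^jb},
\qquad\text{that is,}\qquad |\mathcal D_j|\,b\le2\cdot27^ju .
\]
For $\Delta\ge1$, the queries that lie in two boxes of $\mathcal D_j$ whose levels
differ by at least $\Delta$ therefore have measure at most
\[
|\mathcal D_j|\cdot3^j\cdot3^{1-\Delta}b\le6\cdot81^j3^{-\Delta}u .
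\]

For $q\in Q_a$, let $t_a(q)$ be the least integer $t\ge0$ such that, for every
$j\ge1$, any two levels $l$ with $B_l(q)\in\mathcal D_j$ differ by at most $5j+t$.
Summing the last bound over $j$, with $\Delta=5j+t+1$, shows that $t_a(q)>t$ for at
most a $3^{-t}$ fraction of $Q_a$. So $t_a$ has average at most $3/2$ on $Q_a$.
Summing over all addresses,
\begin{equation}\label{eq:slack}
\E_q\sum_{a\in N(q)}t_a(q)\le\tfrac32s .
\end{equation}

\paragraph{Bad Levels.}
Fix $q$ and put $\kappa=\lceil\lg_3(2\beta)\rceil$. Call a level $l$ \emph{bad} for $q$
if, for some $i\ge1$, at least $i$ addresses $a\in N(q)$ have
$\pi(a,B_l(q))\ge3^{-\kappa i}$.

For each $a\in N(q)$, choose a level $l_a$ that maximizes $\pi(a,B_{l_a}(q))$, and place
mass $5\kappa+t_a(q)$ at $l_a$. Suppose that $l$ is bad, and take $i$ addresses that
witness this. Each of them satisfies $|l-l_a|\le5\kappa i+t_a(q)$. Let
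$\rho=5\kappa i+\max_at_a(q)$, the maximum being over the witnesses. Then the interval
of radius $\rho\ge1$ around $l$ carries mass at least $\rho$.

Choose disjoint intervals among these greedily, in order of decreasing radius. Every
bad level is within distance $2\rho$ of the centre of a chosen interval of radius
$\rho$. So the number of bad levels is at most five times the total mass.
By~\eqref{eq:slack}, a uniform query has $O(s\lg\beta)$ bad levels in expectation.
Badness does not depend on $Z$, and $\E_Z\psi(q)=1$. The bad levels thus contribute
$O(s\lg\beta)$ to the quantity in the lemma.

\paragraph{The Other Levels.}
Suppose that $l$ is not bad for $q$, and let $B=B_l(q)$. List $N(q)$ as
$a_1,a_2,\dots$ in order of decreasing density in $B$. Then
$\pi(a_i,B)<3^{-\kappa i}\le(2\beta)^{-i}$. For every query $q'$,
\[
\E_Z[\psi(q)\psi(q')]=\beta^{|N(q)\cap N(q')|}
\le1+\sum_i\beta^i\,\one[a_i\in N(q')],
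\]
because the size of the intersection is at most the largest index that occurs in it.
The average of the right side over $q'\in B$ is at most $2$. Hence
$\E_Z[\psi(q)\one[B\text{ is overloaded}]]\le2\eps$. Summing over the levels proves
Lemma~\ref{lem:spread}.

\section{Matching Upper Bounds}\label{sec:upper}
The upper bounds are combinations of known constructions.

\begin{theorem}\label{thm:upper}
Let $w$ be a sufficiently large constant times $\lg n$. For $1\le t_u\le n$, unweighted
range counting has a deterministic data structure with amortized update time $O(t_u)$
and worst case query time
\[
O\left(\frac{\lg n}{\lg t_u}\cdot\frac{\lg n}{\lg(2+t_u/\lg n)}\right)
\ \text{ if }t_u\ge\lg n,\qquad
2^{O(\lg n/t_u)}\cdot\frac{\lg^2n}{\lg\lg n}\ \text{ if }t_u\le\lg n .
\]
\end{theorem}
\begin{proof}
By J\'aJ\'a, Mortensen and Shi~\cite{JMS04}, with fusion trees~\cite{FW93} for the
reduction to rank space, a static set of $k\le n$ points can be stored in $O(k)$ cells
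so that dominance counting takes $O(\lg n/\lg\lg n)$ probes. Computation is free, so
building this structure costs $O(k)$ probes. We apply the logarithmic method of Bentley
and Saxe~\cite{BS80}. Write the current number of points in base $\beta$, with digits
$d_i$.

For $t_u\le\lg n$, take $\lg\beta=\lceil\lg n/t_u\rceil$ and keep $d_i$ static
structures of $\beta^i$ points for each $i$. A point takes part in $O(\lg_\beta n)=O(t_u)$
rebuildings, and a query consults $O(\beta\lg_\beta n)$ structures.

For $\lg n\le t_u\le\lg^3n$, take $\beta=\lceil2+t_u/\lg n\rceil$ and keep one structure
of $d_i\beta^i$ points for each $i$. A point takes part in
$O(\beta\lg_\beta n)=O(t_u)$ rebuildings, and a query consults $O(\lg_\beta n)$
structures. In this range $\lg t_u=\Theta(\lg\lg n)$.

For $t_u\ge\lg^3n$, take $\beta=\lceil t_u^{1/6}\rceil$. A $\beta$-ary tree over $[n]$
maintains prefix counts so that an insertion changes $O(\beta\lg_\beta n)$ counters and a
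query adds $O(\lg_\beta n)$ of them. The product of two such trees has update time
$O((\beta\lg_\beta n)^2)=O(t_u)$ and query time $O(\lg_\beta^2n)$.
\end{proof}

\section{Concluding Remarks}\label{sec:conclude}
Theorems~\ref{thm:main} and~\ref{thm:upper} determine the cell probe trade-off of
dynamic planar range counting for logarithmic cell size. The trade-off is the same for
exact counting and for parity with bounded error.

For $\Theta(\lg n)$-bit weights, Theorem~\ref{thm:main} improves
on~\eqref{eq:larsen}, but we have no matching data structure when $t_u$ is below
$\lg^{2+\eps}n$. In particular, we have not decided whether the weighted problem
requires $\max\{t_u,t_q\}=\Omega(\lg^2n)$. An amortized bound of this kind would need
progress on static lower bounds. Suppose that the static weighted problem could be
solved with $O(k\lg^{1/3}n)$ cells and $O(\lg n/\lg\lg n)$ probes. The logarithmic method
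with base $\lg^{1/3}n$ would then make both operations run in
$O((\lg n/\lg\lg n)^2)$ time. Ruling out such a static structure is beyond what cell
sampling gives.

\end{document}
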